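\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\TT}{\mathbb T}\newcommand{\FF}{\mathbb F}
\newcommand{\rL}{\mathrm L}\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\ap}{\mathrm{ap}}\newcommand{\ac}{\mathrm{ac}}\newcommand{\rsc}{\mathrm{sc}}
\newcommand{\ot}{\otimes}\newcommand{\bp}{\mathbf p}\newcommand{\bq}{\mathbf q}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}\newcommand{\cR}{\mathcal R}
\newcommand{\triv}{\mathbf 1}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Tr}{Tr}

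\begin{document}
\begin{center}
\textbf{\LARGE A complete invariant for free Bogoljubov crossed products by the integers with almost periodic part of dimension at least two}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\textbf{Abstract.} We classify the free Bogoljubov crossed products by $\ZZ$ whose orthogonal representation has an almost periodic part of dimension at least two. Nothing is assumed about the weakly mixing part. The invariant consists of a measured graph on the circle, a cost functional on its invariant measures, and the presence or absence of absolutely continuous spectrum. Without singular continuous spectrum exactly four algebras occur, which disproves a conjecture of Raum. With singular continuous spectrum, the crossed product can remember the spectral multiplicity and can have trivial fundamental group.
\end{quote}

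\section{Introduction}

Let $\pi$ be an orthogonal representation of $\ZZ$ on a separable real Hilbert space $H$. It induces an automorphism of Voiculescu's free Gaussian algebra $\Gamma(H)''$ \cite{VDN}, and $M_\pi=\Gamma(H)''\rtimes\ZZ$ is called a \emph{free Bogoljubov crossed product}. These algebras are finite analogues of the continuous cores of free Araki--Woods factors \cite{Shl99}. They include strongly solid factors that are not free group factors \cite{HS}.

Raum \cite{Raum} began their classification, mainly for representations whose almost periodic part $\pi_\ap$ has dimension at least two. This is exactly the case in which $A_\pi=\rL\ZZ$ has non-amenable relative commutant. He showed that $M_\pi$ depends on $\pi_\ap$ only through its dimension and the subgroup of the circle generated by its eigenvalues. He described $M_\pi$ for periodic $\pi$, and proved that all faithful two dimensional representations give the same factor. In the other direction, he recovered a corner of the $A_\pi$-bimodule $\rL^2(M_\pi)$ from $M_\pi$, and so separated six classes of such representations. He conjectured that for faithful almost periodic representations of infinite dimension, the abstract isomorphism class of the eigenvalue group is a complete invariant \cite[Conjecture 4.6]{Raum}.

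Later work has concentrated on representations of $\RR$. Houdayer, Shlyakhtenko and Vaes \cite{HSV} classified a family of free Araki--Woods factors whose spectral measure has atoms, and Keneda and Shlyakhtenko \cite{KS} classified a family of free Bogoljubov flows up to cocycle conjugacy. In those problems an isomorphism respects the dual action, which an isomorphism of crossed products need not do. Recently the free group factors were shown to be isomorphic \cite{OpenAI,Shl26}, and Chakraborty \cite{Cha} determined which continuous cores of free Araki--Woods factors are stabilised free group factors.

We give a complete invariant for $M_\pi$ whenever $\dim\pi_\ap\ge2$. Write $\TT=\RR/\ZZ$, identify $A_\pi$ with $\rL^\infty(\TT)$, and decompose $\pi=\pi_\ap\oplus\pi_\rsc\oplus\pi_\ac$ into its atomic, singular continuous and absolutely continuous parts. Let $\mu$ be a spectral measure of the complexification of $\pi$, and let $\kappa_\pi$ be a symmetric probability measure equivalent to $\sum_{n\ge0}\mu^{*n}$. The atoms of $\kappa_\pi$ form the \emph{eigenvalue group} $\Lambda_\pi$. Let $\nu_\pi$ be the law of $(x,x+s)$, where $x$ is uniform in $\TT$ and $s$ is independent of $x$ with law $\kappa_\pi$. We view $\nu_\pi$ as a measure on the edges of a graph with vertex set $\TT$. Denote by $m_\pi(x,z)$ the spectral multiplicity of $\pi$ at $z-x$, and by $m_\pi^\rsc(x,z)$ that of $\pi_\rsc$.

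Call a measure $\omega=h\nu_\pi$, with $0\le h\le\infty$, \emph{invariant} if the following holds for $\kappa_\pi\ot\kappa_\pi$-almost every $g\in\TT^2$: on the set where $\nu_\pi$ is equivalent to its translate by $g$, the measure $\omega$ equals its translate by $g$. The \emph{cost} of $\omega$ is
\[
 c_\pi(\omega)=\int m_\pi^\rsc\,d\omega\in[0,\infty].
\]
A Borel set $X\subset\TT$ is a \emph{complete section} for $\pi$ if $X+\Lambda_\pi$ is conull. An \emph{equivalence} from $\pi$ to $\rho$ is a non-singular isomorphism $\varphi:X\to Y$ between complete sections such that $\varphi\times\varphi$ carries the class of $\nu_\pi|_{X^2}$ to that of $\nu_\rho|_{Y^2}$. Let $\varphi'$ be its Radon--Nikodym derivative. It induces a bijection $\omega\mapsto\omega^\varphi$ between invariant measures, determined by
\[
 \omega^\varphi|_{Y^2}=(\varphi\times\varphi)_*\bigl((\varphi'\ot\varphi')\,\omega|_{X^2}\bigr);
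\]
see Lemma \ref{lem:invariant}.

\begin{thmstar}[See Theorem \ref{thm:main}]\label{A}
Let $\pi,\rho$ be orthogonal representations of $\ZZ$, with $\pi$ faithful and $\dim\pi_\ap\ge2$, and let $t>0$. Then $M_\pi^t\cong M_\rho$ if and only if the following three conditions hold.
\begin{enumerate}
\item $\dim\rho_\ap\ge2$.
\item $\pi_\ac$ and $\rho_\ac$ are both zero or both non-zero.
\item There is an equivalence $\varphi$ from $\pi$ to $\rho$ with $c_\pi(\omega)=t^2c_\rho(\omega^\varphi)$ for every invariant measure $\omega$.
\end{enumerate}
\end{thmstar}

Faithfulness only ensures that $M_\pi$ is a factor. The non-faithful representations are covered by the next result, by which four of Raum's six classes each consist of a single algebra.

\begin{thmstar}[See Corollary \ref{cor:four}]\label{B}
The representations with $\dim\pi_\ap\ge2$ and $\pi_\rsc=0$ give exactly four algebras $M_\pi$. They are distinguished by whether $\Lambda_\pi$ is finite and whether $\pi_\ac=0$. In particular, all faithful almost periodic representations of dimension at least two give the same factor, and Raum's conjecture is false.
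\end{thmstar}

Singular continuous spectrum behaves very differently. Below, $\triv$ is the trivial representation. The multiplicity in the first statement cannot be seen from the $A_\pi$-bimodule $\rL^2(M_\pi)$.

\begin{thmstar}[See Corollaries \ref{cor:mult} and \ref{cor:group}]\label{C}
Let $\sigma\ne0$ be a mixing representation with simple singular spectrum and let $n,n'\in\{1,2,\dots,\infty\}$. Then $M_{2\cdot\triv\oplus n\sigma}^t\cong M_{2\cdot\triv\oplus n'\sigma}$ if and only if $n=t^2n'$. Moreover, there are such a $\sigma$ and faithful two dimensional representations $\pi_1,\pi_2$ for which $M_{\pi_1\oplus\sigma}$ and $M_{\pi_2\oplus\sigma}$ are not stably isomorphic.
\end{thmstar}

Section \ref{sec:structure} presents the corners of $M_\pi$ as algebras of weighted graphs with a hyperfinite II$_1$ factor at each vertex. Section \ref{sec:flex} proves that weights with equal costs give isomorphic algebras. Section \ref{sec:rigid} locates $A_\pi$ inside $M_\pi$ and recovers the cost by a mass transport argument. The theorems above are deduced in Section \ref{sec:class}.

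Several ideas come from earlier work. Sliding edges and passing to complete sections are taken from Gaboriau's theory of cost \cite{Gab}, and our cost scales like the parameter of the interpolated free group factors \cite{Dyk94,Rad}. Raum already used orbit equivalence for a single pair of eigenvalues, and used \cite{HS} to intertwine $A_\pi$ into $A_\rho$. Exchanging one free summand by a bimodule isomorphism over the other appears, for flows, in \cite[Lemmas 3.2 and 3.3]{Cha}. Invariance under translations outside $\Lambda_\pi^2$ has to be considered because a singular measure can be quasi-invariant under an uncountable group; see \cite{HMP}. The disproof of Raum's conjecture does not need the isomorphism of the free group factors.

We do not obtain a classification when both almost periodic parts have dimension at most one, because our method for locating $A_\pi$ needs a non-amenable relative commutant.

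\section{Preliminaries}

Von Neumann algebras have separable predual, inner products are linear in the first variable, and $0\cdot\infty=0$. An isomorphism \emph{over $B$} preserves the trace and is the identity on $B$.

\subsection{Operator valued semicircular systems}

A \emph{symmetric bimodule} over a tracial algebra $B$ is a $B$-bimodule $H$ with an anti-unitary involution $J$ satisfying $J(a\xi b)=b^*(J\xi)a^*$. Shlyakhtenko's algebra $\Phi(B,H)$ acts on the Fock space $\rL^2(B)\oplus\bigoplus_{n\ge1}H^{\ot_Bn}$. It is generated by $B$ and the operators $s(\xi)=\ell(\xi)+\ell(J\xi)^*$, for vectors $\xi$ that are left and right bounded. It is tracial, and the Fock space is its $\rL^2$-space. A tensor $\xi_1\ot\dots\ot\xi_n$ of bounded vectors corresponds to the Wick word
\begin{equation}\label{eq:wick}
 \sum_{j=0}^n\ell(\xi_1)\cdots\ell(\xi_j)\,\ell(J\xi_{j+1})^*\cdots\ell(J\xi_n)^*\in\Phi(B,H).
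\end{equation}
For a tracial inclusion $B\subset D$ put $\Ind_B^DH=\rL^2(D)\ot_BH\ot_B\rL^2(D)$. Then
\begin{equation}\label{eq:free}
 \Phi(B,H_0\oplus H_1)=\Phi(B,H_0)*_B\Phi(B,H_1),\qquad D*_B\Phi(B,H)=\Phi(D,\Ind_B^DH).
\end{equation}
For all this see \cite{Shl99} and \cite[Section 3]{KV}. If a projection $e\in B$ has central support $1$, inserting partial isometries of $B$ between the letters of a word gives
\begin{equation}\label{eq:corner}
 e\Phi(B,H)e=\Phi(eBe,eHe).
\end{equation}

\subsection{Free Bogoljubov crossed products and free group factors}\label{sec:known}

We have $M_\pi=\Phi(A_\pi,H_\pi)$, where $H_\pi=\int^\oplus\mathbb C^{m_\pi(x,z)}\,d\nu_\pi(x,z)$ \cite[Section 7]{Shl99}. Hence the $A_\pi$-bimodule $\rL^2(M_\pi)$ has spectral class $[\nu_\pi]$. We use the following facts from \cite[Section 3]{Raum}, where $d=\dim\pi_\ap$.
\begin{itemize}
\item $M_{\pi_\ap}=A_\pi\rtimes\FF_d$, with the basis of $\FF_d$ acting by rotations. A two dimensional irreducible summand with eigenvalues $\pm\lambda$ contributes the rotations $\lambda$ and $0$. A one dimensional summand contributes its eigenvalue $0$ or $1/2$.
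\item $Q_\pi:=A_\pi'\cap M_\pi=A_\pi\ot\rL G$, where $G$ is the kernel of $\FF_d\to\Lambda_\pi$. So $G$ is a non-abelian free group if $d\ge2$, and $Q_\pi$ is abelian otherwise.
\item $M_\pi$ is a factor if and only if $\pi$ is faithful.
\end{itemize}

\begin{theorem}[\cite{OpenAI}; see also \cite{Shl26}]\label{thm:fgf}
The interpolated free group factors $\rL\FF_r$, $1<r\le\infty$, are all isomorphic.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.5]{HS}; see \cite[Theorem 2.7]{Raum} for corners}]\label{thm:hs}
If $P\subset pM_\rho p$ is amenable and its normaliser generates a non-amenable algebra, then $P\prec_{M_\rho}A_\rho$.
\end{theorem}

\begin{theorem}[{\cite[Section 7]{Voi}; see also the introduction of \cite{HS}}]\label{thm:voi}
If $A$ is a diffuse abelian subalgebra of a free group factor $N$, then the $A$-bimodule $\rL^2(N)$ is not disjoint from $\rL^2(A)\ot\rL^2(A)$.
\end{theorem}

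\subsection{Measured graphs and invariant measures}

Fix $\pi$ and write $\kappa=\kappa_\pi$ and $\Lambda=\Lambda_\pi$. Then $\kappa*\kappa\ll\kappa$ and $\kappa(\{0\})>0$. Since $\TT$ is connected, the absolutely continuous part of $\kappa$ is zero or equivalent to $\Leb$.

A \emph{measured graph} is a triple $(X,\tau,\nu)$, where $X\subset\TT$ is non-null, $\tau\sim\Leb|_X$ is finite, and $\nu\sim\nu_\pi|_{X^2}$ is finite and symmetric. According to the type of $z-x$, the set $X^2$ splits into a discrete part $\cR=\{z-x\in\Lambda\}$, a singular continuous part and an absolutely continuous part. Write $\nu(dx,dz)=\tau(dx)\nu_x(dz)$. The \emph{path measure} $x_0$--$x_1$--$\cdots$--$x_n$ is $\tau(dx_0)\nu_{x_0}(dx_1)\cdots\nu_{x_{n-1}}(dx_n)$. It is unchanged by reversing the path. Deleting vertices sends it to a measure that is absolutely continuous with respect to the shorter path measure. A relative tensor product over $\rL^\infty(X)$ of bimodules $\int^\oplus H_i(x,z)\,d\nu$ is the direct integral of the tensor products of the fibres, with respect to the path measure.

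On $X^4$, with coordinates $(x,x',z',z)$, let $\bp$ be the path measure $x$--$x'$--$z'$--$z$ and let $\bq$ be the path measure $x'$--$x$--$z$--$z'$. They are exchanged by the \emph{flip} $(x,x',z',z)\mapsto(x',x,z,z')$. Choose a flip invariant set $S$ such that $\bp\sim\bq$ on $S$ and $\bp\perp\bq$ off $S$. We call $\omega=h\nu$ \emph{invariant} if
\begin{equation}\label{eq:inv}
 h(x,z)\,\bq=h(x',z')\,\bp\quad\text{on }S .
\end{equation}
For $(\TT,\Leb,\nu_\pi)$, disintegrating over $g=(x'-x,z'-z)$ gives the definition in the introduction.

For a complete section $X$, fix a Borel map $\gamma:\TT\to X$ with $\gamma(x)-x\in\Lambda$ and $\gamma|_X=\mathrm{id}$. For $m:\TT^2\to[0,\infty]$ put
\[
 m^X(x,z)=\sum_{\gamma(x')=x,\ \gamma(z')=z}m(x',z')\qquad(x,z\in X).
\]

\begin{lemma}\label{lem:invariant}
\begin{enumerate}
\item Invariance depends only on $\tau$ and the class of $\nu$. A measure $\omega$ is invariant for $\tau$ if and only if $(k\ot k)\omega$ is invariant for $k\tau$.
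\item Invariant measures on $\TT^2$ are preserved by $\Lambda^2$. If $X$ is a complete section, restriction is a bijection onto the invariant measures of $(X,\Leb,\nu_\pi|_{X^2})$, and $\int_{\TT^2}m\,d\omega=\int_{X^2}m^X\,d\omega$.
\item On the absolutely continuous part, an invariant measure is a constant multiple of $\tau\ot\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition \eqref{eq:inv} says that $\omega(dx,dz)\nu_x(dx')\nu_z(dz')$ is flip invariant on $S$. Changing $\nu$ by a symmetric density $f$ multiplies this measure by the flip invariant function $f(x,x')f(z,z')$. Replacing $\tau$ by $k\tau$ divides it by $k(x)k(z)$. This proves (1).

The quadruples with $x'-x,\,z'-z\in\Lambda$ lie in $S$. On them \eqref{eq:inv} says that translations by $\Lambda^2$ preserve $\omega$, wherever they are defined. So an invariant measure on $X^2$ has a unique $\Lambda^2$-invariant extension to $\TT^2$, and the integral formula follows. For this extension, translation by an element of $\Lambda^4$ preserves $S$ and multiplies both sides of \eqref{eq:inv} by the same density. The translates of $X^4$ cover $\TT^4$, so the extension is invariant. This proves (2).

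For (3), choose $\nu$ with absolutely continuous part $\tau\ot\tau$. Then $\bp$ and $\bq$ both have absolutely continuous part $\tau^{\ot4}$, so $h(x,z)=h(x',z')$ for $\tau^{\ot4}$-almost every quadruple.
\end{proof}

\subsection{The level of an edge}

\begin{proposition}\label{prop:level}
A measured graph carries a symmetric Borel function $F:X^2\to[0,1]$, called the \emph{level}, that equals $0$ exactly on the discrete part, equals $1$ exactly on the absolutely continuous part, and has the following properties.
\begin{enumerate}
\item[(F1)] For almost every path $x$--$y$--$z$ we have $F(x,z)\ge\max(F(x,y),F(y,z))$. If moreover $F(x,y)=0$, then $F(x,z)=F(y,z)$.
\item[(F2)] On the set where $0<F(x,z)<1$ and $F(x,y)\ge F(x,z)$, the path measures $x$--$y$--$z$ and $y$--$x$--$z$ are mutually singular.
\end{enumerate}
\end{proposition}

\begin{proof}
We may take $X=\TT$, and $F$ will be a function of $z-x$. Call a tuple of random points of $\TT$ \emph{generic} if its law is absolutely continuous with respect to a power of $\kappa$. Genericity survives conditioning on an event, changing signs, and replacing two entries by their sum.

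Choose $\mathcal D\subset\TT^2$ such that $(u,s)\mapsto(u,s+u)$ sends $(\kappa\ot\kappa)|_{\mathcal D}$ to a measure absolutely continuous with respect to $\kappa\ot\kappa$, and sends the rest of $\kappa\ot\kappa$ to a singular one. Write $u\prec s$ for $(u,s)\in\mathcal D$. For generic $(u,s)$, we have $u\prec s$ almost surely if and only if $(u,s+u)$ is generic. In that case $(u,s+u,v)$ is generic whenever $(u,s,v)$ is. For generic $(u,s,v)$ it follows that
\begin{align}
 u\prec s\ &\Longrightarrow\ u\prec s+v\ \text{ and }\ -u\prec s+u,\label{eq:m1}\\
 u\prec s\text{ and }v\prec s\ &\Longrightarrow\ u+v\prec s.\label{eq:m2}
\end{align}
For \eqref{eq:m2}, note that $v\prec s+u$ by \eqref{eq:m1}, so that $(u,v,s+u+v)$ is generic.

Let $I(s)$ be the class of $\{u:u\prec s\}$ in the measure algebra of $\kappa$. Then $I(-s)=-I(s)$, and \eqref{eq:m1} gives $I(s)\subset I(s+v)$ for generic $(s,v)$. Applying this also to the pair $(s+u,-u)$, we obtain
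\begin{equation}\label{eq:m3}
 u\prec s\ \Longrightarrow\ I(u)\subset I(s+u)=I(s).
\end{equation}

\emph{Claim.} If $(u,s)$ is generic, $u\prec s$, $u\notin\Lambda$ and $I(u)=I(s)$, then the laws of $u$ and $s$ are absolutely continuous with respect to $\Leb$.

Two independent copies of a random variable can agree only on atoms of its law. So we may assume $I(u)=I(s)=I_0$ for a fixed Borel set $I_0$, with $\Sigma=\{I=I_0\}$ non-null. Then $u\in C:=\Sigma\cap I_0$. By \eqref{eq:m1} and \eqref{eq:m3}, $I_0$ is symmetric, and hence so is $\Sigma$. For almost every $(u_1,u_2)\in C^2$ we have $u_1\prec u_2$, and $u_1+u_2\in C$ by \eqref{eq:m2} and \eqref{eq:m3}. Thus the symmetric measure $\beta=\kappa|_C$ satisfies $\delta_v*\beta\ll\beta$, and therefore $\delta_v*\beta\sim\beta$, for $\beta$-almost every $v$.

So $\beta$ is carried by the Borel group $W=\{v:\delta_v*\beta\sim\beta\}$ and is quasi-invariant under it. By Mackey's theorem \cite[Theorem 7.1]{Mac}, $W$ has a second countable locally compact group topology, inducing its Borel structure, for which $\beta$ is equivalent to Haar measure. The inclusion $W\to\TT$ is Borel, hence continuous. So $W$ is a Lie group, and it is countable or equal to $\TT$. Since $\beta$ is not carried by $\Lambda$, we get $\beta\sim\Leb$. Hence $u$ has an absolutely continuous law. So does $s=(s+u)-u$, because $(u,s+u)$ is generic. This proves the claim.

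Put $F=0$ on $\Lambda$, $F=1$ on the absolutely continuous part of $\kappa$, and $F(s)=\kappa(I(s))/2$ elsewhere. The last value is positive since $0\in I(s)$. Property (F1) follows from $I(s)\subset I(s+v)$ and \eqref{eq:m3}, because convolution preserves non-atomicity and absolute continuity, and $u\prec s$ for all $u\in\Lambda$.

Suppose that a random triple has a law absolutely continuous with respect to both path measures in (F2), and that $0<F(x,z)<1$. Put $u=x-y$ and $s=z-x$. Both $(u,s)$ and $(u,s+u)$ are generic, so $u\prec s$. If $u\in\Lambda$, then $F(u)=0<F(s)$. The case $F(u)=1$ is excluded by $s=(s+u)-u$. Otherwise \eqref{eq:m3} and the claim give $F(u)<F(s)$. This proves (F2).
\end{proof}

Applying (F1) to both $\bp$ and $\bq$ shows that $F(x,z)=F(x',z')$ on $S$.

\section{General structure of the corners of $M_\pi$}\label{sec:structure}

Let $(X,\tau,\nu)$ be a measured graph. Put $A=\rL^\infty(X)$ and $B=A\ot R$, where $R$ is the hyperfinite II$_1$ factor. The $B$-bimodule
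\[
 \cS=\rL^2(B)\ot_A\rL^2(\nu)\ot_A\rL^2(B)
\]
has the cyclic vector $\Omega=1\ot1\ot1$, and its algebra of endomorphisms is $\cC_0=\rL^\infty(\nu)\ot R^{\mathrm{op}}\ot R$. A \emph{weight} is a Borel function $m:X^2\to[0,\infty]$. Let $p_m\in\cC_0\ot\mathcal B(\ell^2)$ be a projection with centre valued trace $m$, and put $K(m)=p_m(\cS\ot\ell^2)$. For symmetric $m$ define
\[
 H(m)=K(m/2)\oplus\overline{K(m/2)},\qquad N(m)=N(X,\tau,m)=\Phi(B,H(m)),
\]
where $J$ exchanges the two summands. Then $H(m+m')\cong H(m)\oplus H(m')$, and $H(m)\cong K(m)$ as bimodules. We call $m$ \emph{generating} if the $A$-bimodule $\rL^2(N(m))$ has spectral class $[\nu]$. This depends only on the set $\{m>0\}$, and persists when that set is enlarged.

Multiplying $\tau$ by a constant, or changing $\nu$ within its class, does not affect $N(m)$. Let $e\in B$ be a projection with centre valued trace $k>0$. Then $eBe\cong A\ot R$, and compressing a module over $R\ot R^{\mathrm{op}}$ by a projection of trace $k(x)k(z)$ divides its dimension by $k(x)k(z)$. So \eqref{eq:corner} gives
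\begin{equation}\label{eq:scale}
 \bigl(Ae\subset eN(X,\tau,m)e\bigr)\cong\bigl(A\subset N(X,k\tau,m/(k\ot k))\bigr).
\end{equation}

\begin{proposition}\label{prop:normal}
Assume $\dim\pi_\ap\ge2$ and let $X$ be a complete section. On $(X,\Leb,\nu_\pi|_{X^2})$, let $m$ be $\infty$ on the discrete part and $m_\pi^X$ elsewhere. Then $1_XM_\pi1_X\cong N(m)$ over $\rL^\infty(X)$. In particular, $m$ is generating.
\end{proposition}

\begin{proof}
For a Borel multigraph $\mathfrak g$ on $\TT$ with countable degrees, whose edges join points differing by elements of $\Lambda$, let $\rL(\mathfrak g)$ be the von Neumann algebra of the free groupoid on $\mathfrak g$. Disjoint unions of edge sets correspond to free products over $A_\pi$. Sliding the ends of some edges along the remaining edges is a change of free generators, so it does not change $\rL(\mathfrak g)$. By Section \ref{sec:known}, $M_{\pi_\ap}=\rL(\mathfrak g)$, where $\mathfrak g$ has one edge $x\to x+\lambda$ for each $x$ and each basis element of $\FF_d$, acting by $\lambda$. Since $M_\pi=M_{\pi_\ap}*_{A_\pi}M_{\pi_\rsc\oplus\pi_\ac}$, we may replace $M_{\pi_\ap}$ by any algebra isomorphic to it over $A_\pi$.

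\emph{Step 1. We may assume that there are infinitely many loops at every vertex.} Two basis elements acting by $1/2$ can be replaced by one of them and their product. This gives the assertion if $d=\infty$, and gives at least one loop at every vertex if $2\le d<\infty$. Two loops at each point of a set $U$ form a free factor $(\rL^\infty(U)\ot\rL\FF_2)\oplus\rL^\infty(U^c)$. By Theorem \ref{thm:fgf} they can be replaced by infinitely many loops. If $\Lambda=0$, apply this with $U=\TT$. Otherwise there are edges $x\to x+\lambda$ with $\lambda\neq0$. Take $U$ disjoint from $U+\lambda$, slide a loop from $x+\lambda$ to $x$ for each $x\in U$, replace the two loops at $x$ by infinitely many, and slide one back. Finitely many such sets $U$ cover $\TT$.

\emph{Step 2. Passing to $X$.} Sliding one end of suitable loops along the original edges, we obtain the graph $\mathfrak g_\infty$ with infinitely many edges between any two points of the same $\Lambda$-coset. It depends only on $\Lambda$. So we may assume that every element of $\Lambda$ is an eigenvalue of infinite multiplicity; compare \cite[Theorem 4.2]{Raum}.

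Adding the edges $x\to\gamma(x)$, $x\notin X$, does not change $\mathfrak g_\infty$ up to isomorphism. These edges generate the algebra $D$ of the equivalence relation $\gamma(x)=\gamma(z)$. Hence $M_\pi\cong D*_{A_\pi}M_\pi=\Phi(D,\Ind_{A_\pi}^D H_\pi)$ over $A_\pi$. The projection $1_X$ has central support $1$ in $D$, and $1_XD1_X=A:=\rL^\infty(X)$. By \eqref{eq:corner}, $1_XM_\pi1_X\cong\Phi(A,H^X)$, where the symmetric bimodule $H^X$ has fibres $\bigoplus_{\gamma(x')=x,\gamma(z')=z}H_\pi(x',z')$. Its multiplicity function is $m$.

\emph{Step 3. Inserting $R$.} The diagonal part of $H^X$ generates the free factor $A\ot\rL\FF_\infty$. Since $\rL\FF_\infty\cong R*\rL\FF_\infty$ \cite{Dyk94}, we get
\[
 \Phi(A,H^X)\cong B*_A\Phi(A,H^X)=\Phi(B,\Ind_A^BH^X).
\]
It remains to identify $\Ind_A^BH^X$ with $H(m)$ as a symmetric bimodule. Fix a Borel linear order on $X$. Off the diagonal, a symmetric bimodule is $H_+\oplus JH_+$, where $H_+$ is its part over $\{x<z\}$, and in both cases $H_+\cong K(m1_{\{x<z\}})$. On the diagonal, both are the tensor product of the diagonal part of $\cS$ with an infinite dimensional real Hilbert space.
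\end{proof}

\section{Isomorphism results}\label{sec:flex}

Fix a measured graph $(X,\tau,\nu)$.

\subsection{Endomorphisms of induced bimodules}

Let $A\subset N$ be a tracial inclusion with $\rL^2(N)=\int^\oplus L(x,x')\,d\nu$, where zero fibres are allowed. The adjoint induces anti-unitaries $J:L(x',x)\to L(x,x')$. Consider the $N$-bimodule
\[
 \cE=\rL^2(N)\ot_A\rL^2(\nu)\ot_A\rL^2(N)=\int^\oplus L(x,x')\ot L(z',z)\,d\bp
\]
with its cyclic vector $\Omega=1\ot1\ot1$, and let $\cC$ be its algebra of endomorphisms. For $\eta\in\cE$, the field $\eta^\flat(x,x',z',z)=(J\ot J)\eta(x',x,z,z')$ is defined $\bq$-almost everywhere.

\begin{lemma}\label{lem:frob}
For $\xi,\eta\in\cE$, the identity
\begin{equation}\label{eq:adj}
 \langle\xi,w\Omega w'\rangle=\langle w^*\Omega w'^*,\eta\rangle\qquad(w,w'\in N)
\end{equation}
holds if and only if $\xi$ and $\eta$ vanish off $S$ and $\xi=\frac{d\bq}{d\bp}\eta^\flat$ on $S$. It holds for $\xi=T\Omega$ and $\eta=T^*\Omega$ with $T\in\cC$. If it holds and $h\nu$ is invariant, then the flip carries the measure $h(x,z)\|\xi\|^2\bp$ to $h(x,z)\|\eta\|^2\bp$.
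\end{lemma}

\begin{proof}
The vector $w\Omega w'$ is the field $w(x,x')\ot w'(z',z)$. After flipping the variables on its right side, \eqref{eq:adj} reads
\[
 \int\langle\xi,w\ot w'\rangle\,d\bp=\int\langle\eta^\flat,w\ot w'\rangle\,d\bq .
\]
Multiplying $w$ and $w'$ on both sides by elements of $A$ turns this into an equality of complex measures on $X^4$. Countably many fields $w\ot w'$ are total in almost every fibre, so \eqref{eq:adj} is equivalent to $\xi\bp=\eta^\flat\bq$. This is the first assertion. The second follows from bimodularity of $T$. Finally, \eqref{eq:inv} gives
\[
 h(x,z)\|\xi\|^2\bp=h(x,z)\tfrac{d\bq}{d\bp}\|\eta^\flat\|^2\bq=h(x',z')\|\eta^\flat\|^2\bq,
\]
and the last measure is the flip of $h(x,z)\|\eta\|^2\bp$.
\end{proof}

\begin{proposition}\label{prop:slide}
Let $N=N(m_0)$ with $m_0$ generating. If two weights satisfy $\int m\,d\omega=\int m'\,d\omega$ for all invariant $\omega$, then $\Ind_B^NK(m)\cong\Ind_B^NK(m')$.
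\end{proposition}

\begin{proof}
We have $\cE=\Ind_B^N\cS$, so $\cC_0\subset\cC$. We must show that $p_m$ and $p_{m'}$ are equivalent in $\cC\ot\mathcal B(\ell^2)$. The functional $\psi=\langle\,\cdot\,\Omega,\Omega\rangle$ is faithful on $\cC$. For $f,g\in\rL^\infty(\nu)\subset\cC_0$ and $T\in\cC$ we have
\begin{equation}\label{eq:fTg}
 (fTg)\Omega=f(x',z')\,g(x,z)\,T\Omega .
\end{equation}

\emph{Step 1. The supports of the vectors $T\Omega$, $T\in\cC$, exhaust $S$.} Let $S_0\subset S$ be non-null. After shrinking it, $\bp(S_0)<\infty$ and $d\bq/d\bp$ is bounded above and below on $S_0$. Since $m_0$ is generating, the fibres of $\cE$ are non-zero, so there is a unit vector field $\xi$ on $S_0$. Lemma \ref{lem:frob} provides $\eta\in\cE$ satisfying \eqref{eq:adj}. This identity says that the densely defined maps $w\Omega w'\mapsto w\xi w'$ and $w\Omega w'\mapsto w\eta w'$ are formal adjoints. So the first is well defined and closable, and its closure is affiliated with $\cC$. Its spectral truncations $T_n\in\cC$ satisfy $T_n\Omega\to\xi$.

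\emph{Step 2. The algebra $\cC_0$ centralises $\psi$, and $\cC_0'\cap\cC=\rL^\infty(\nu)$.} For $u\in R$ define $\hat u\in\cC_0$ by $\hat u(w\Omega w')=wu\Omega w'$. Then
\[
 \psi(T\hat u)=\langle uT\Omega,\Omega\rangle=\langle T\Omega,\hat u^*\Omega\rangle=\psi(\hat uT).
\]
The same holds for the copy of $R$ on the right, and for $\rL^\infty(\nu)$ by \eqref{eq:fTg}. These generate $\cC_0$.

If $T$ commutes with $\cC_0$, then $uT\Omega=\hat uT\Omega$ for all $u\in R$. That is, $T\Omega$ is $R$-central in the first tensor factor. The bimodule $\rL^2(N)\ominus\rL^2(B)$ embeds into a multiple of $\cS$. So its tensor product over $A$ with any $A$-module embeds into a multiple of the coarse $R$-bimodule, and has no non-zero central vector. Hence the first tensor factor of $T\Omega$ lies in $\rL^2(A)$, and likewise the last. Thus $T\Omega=f\Omega$ with $f\in\rL^2(\nu)$. By \eqref{eq:fTg}, $f$ is bounded, and so $T=f$.

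\emph{Step 3. Comparison.} In a von Neumann algebra with separable predual, two projections are equivalent if they have the same central support and the same value under every normal semifinite trace.

A central projection of $\cC$ is of the form $1_E\in\rL^\infty(\nu)$ by Step 2. By \eqref{eq:fTg} and Step 1, $1_E(x,z)=1_E(x',z')$ on $S$. So $\infty\cdot1_E\nu$ is invariant, and $m1_E=0$ if and only if $m'1_E=0$. Thus the central supports agree.

Let $\Tr$ be a normal semifinite trace on $\cC$. On its support, $\psi$ has a non-singular density with respect to $\Tr$. By Step 2 this density commutes with $\cC_0$, so it is affiliated with $\rL^\infty(\nu)$. Let $h$ be its inverse, extended by zero. Then $\Tr(p_m)=\int mh\,d\nu$, and
\[
 \Tr(T^*T)=\int h(x,z)\|T\Omega\|^2\,d\bp\qquad(T\in\cC).
\]
Apply $\Tr(T^*T)=\Tr(TT^*)$ to the operators $fTg$, with $f,g$ supported on sets where $h$ is bounded. With $\xi=T\Omega$ and $\eta=T^*\Omega$, this gives $h(x,z)\|\xi\|^2\bp=h(x',z')\|\eta^\flat\|^2\bq$. By Lemma \ref{lem:frob}, \eqref{eq:inv} holds where $\xi\ne0$. By Step 1, $h\nu$ is invariant. Hence $\Tr(p_m)=\Tr(p_{m'})$.
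\end{proof}

\subsection{Weights with the same costs}

\begin{theorem}\label{thm:flex}
Let $m,m'$ be generating symmetric weights with $\int m\,d\omega=\int m'\,d\omega$ for all invariant $\omega$. Then $N(m)\cong N(m')$ over $B$.
\end{theorem}

\begin{proof}
Put $N=N(m/2)$. By Proposition \ref{prop:slide}, $\Ind_B^NK(m/4)\cong\Ind_B^NK(m'/4)$. Adding the conjugate isomorphism gives an isomorphism of symmetric bimodules $\Ind_B^NH(m/2)\cong\Ind_B^NH(m'/2)$. By \eqref{eq:free},
\[
 N(m)=\Phi(N,\Ind_B^NH(m/2))\cong\Phi(N,\Ind_B^NH(m'/2))=N\bigl(\tfrac{m+m'}2\bigr).
\]
The same argument applies with $m$ and $m'$ exchanged.
\end{proof}

\begin{corollary}\label{cor:ac}
Let $m$ be a generating symmetric weight such that $c=\tau(X)^{-2}\int m\,d(\tau\ot\tau)\ge2$, the integral being taken over the absolutely continuous part. Then replacing $m$ by $\infty$ on that part does not change the isomorphism class of $N(m)$.
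\end{corollary}

\begin{proof}
Let $\chi$ be the indicator function of the absolutely continuous part. By Lemma \ref{lem:invariant}(3) and Theorem \ref{thm:flex}, we may assume $m=c$ there. Since $K(\chi)=\rL^2(B)\ot\rL^2(B)$, we have $N(2\chi)=B*\rL\FF_2$ and $N(\infty\chi)=B*\rL\FF_\infty$. If $c<\infty$, Theorem \ref{thm:fgf} gives
\[
 N(m)=N(m-2\chi)*\rL\FF_2\cong N(m-2\chi)*\rL\FF_\infty=N(m+\infty\chi).\qedhere
\]
\end{proof}

\section{Rigidity results}\label{sec:rigid}

\subsection{The position of $A_\pi$}

In this subsection $M_\pi$ and $M_\rho$ are corners of a II$_1$ factor $\mathcal M$, and $\dim\pi_\ap\ge2$. Call a partial isometry $v\in\mathcal M$ \emph{conjugating} if $vv^*\in Q_\pi$, $v^*v\in Q_\rho$ and $v^*A_\pi v=A_\rho v^*v$.

\begin{lemma}\label{lem:local}
For every non-null $U\subset\TT$ there is a non-zero conjugating $v$ with $vv^*\le1_U\in A_\pi$. Moreover, $\dim\rho_\ap\ge2$.
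\end{lemma}

\begin{proof}
Put $p=1_U$. After shrinking $U$ and conjugating by a unitary of $\mathcal M$, we may assume $p\in M_\rho$. The relative commutant $Q_\pi p$ of $A_\pi p$ is non-amenable. Apply Theorem \ref{thm:hs} and Popa's criterion \cite[Theorem 2.1]{Popa}, and shrink $U$ again. We obtain a projection $q\in A_\rho$, a normal unital $*$-homomorphism $\theta:A_\pi p\to A_\rho q$, and a non-zero partial isometry $v_0\in pM_\rho q$ with $av_0=v_0\theta(a)$.

Put $C=\theta(A_\pi p)$, $D=C'\cap qM_\rho q$ and $f=v_0^*v_0\in D$, and let $\bar f$ be the central support of $f$ in $D$. Then $v_0^*Q_\pi v_0=fDf$ and $v_0^*A_\pi v_0=Cf$. So $D\bar f$ has the diffuse centre $C\bar f$, and the factors $D_y$ in its central decomposition are interpolated free group factors. The subalgebra $A_\rho\bar f\subset D\bar f$ is $\rL^\infty(T_0,\lambda)$ for some $T_0\subset\TT$, where the trace gives the measure $\lambda\sim\Leb|_{T_0}$. Disintegrate $\lambda=\int\lambda_y\,dy$ over $C\bar f$.

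Suppose that almost all $\lambda_y$ are non-atomic. By Theorems \ref{thm:fgf} and \ref{thm:voi}, the spectral class of $\rL^2(D_y)$ is not singular to $\lambda_y\ot\lambda_y$. Since $\rL^2(D\bar f)\subset\rL^2(M_\rho)$, the measure $\lambda^{(2)}=\int\lambda_y\ot\lambda_y\,dy$ is not singular to $\nu_\rho$. Choose a symmetric set $E$ such that $\lambda^{(2)}\ll\nu_\rho$ on $E$ and $\lambda^{(2)}\perp\nu_\rho$ off $E$.

Pick $y$ at random, and then $x_1,x_2,x_3$ independently with law $\lambda_y$. The event $(x_1,x_2),(x_1,x_3)\in E$ has positive probability. Conditioned on it, the law of the triple is absolutely continuous with respect to the path measure $x_2$--$x_1$--$x_3$ of $\nu_\rho$. So $(x_2,x_3)\in E$ almost surely, and the law is absolutely continuous with respect to the other two path measures as well. All three pairs lie in the singular continuous part. Indeed, they avoid the discrete part because $\lambda_y$ is non-atomic, and $\lambda^{(2)}\perp\Leb\ot\Leb$ because $C\bar f$ is diffuse. Now (F2) gives both $F(x_1,x_2)<F(x_1,x_3)$ and the reverse inequality, which is absurd.

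So $\lambda_y$ has an atom for a non-null set of $y$. Selecting one atom measurably gives a non-zero projection $g\in A_\rho\bar f$ with $A_\rho g=Cg$. Take a non-zero partial isometry $w\in D$ with $ww^*\le f$ and $w^*w\le g$. Then $v=v_0w$ is conjugating. It identifies a corner of $Q_\pi$ with a corner of $Q_\rho$. So $Q_\rho$ is not abelian, and $\dim\rho_\ap\ge2$.
\end{proof}

A conjugating $v$ induces a non-singular isomorphism $\varphi_v:X_v\to Y_v$ between the supports of $\mathrm E_{A_\pi}(vv^*)$ and $\mathrm E_{A_\rho}(v^*v)$.

\begin{proposition}\label{prop:global}
There is a conjugating $v$ such that $\varphi_v$ is an equivalence from $\pi$ to $\rho$.
\end{proposition}

\begin{proof}
Let $v,w$ be conjugating. The algebra $Q_\pi$ has centre $A_\pi$, and its actions on $\rL^2(M_\pi)$ commute with both actions of $A_\pi$. So $vv^*\rL^2(M_\pi)ww^*$ has spectral class $[\nu_\pi|_{X_v\times X_w}]$. The same holds for $\rho$, so $\varphi_v\times\varphi_w$ carries this class to $[\nu_\rho|_{Y_v\times Y_w}]$. Looking at the atoms of the conditional measures, we see that $X_v+\Lambda_\pi$ and $X_w+\Lambda_\pi$ are disjoint if and only if $Y_v+\Lambda_\rho$ and $Y_w+\Lambda_\rho$ are.

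Take a maximal family of non-zero conjugating partial isometries for which these saturations are pairwise disjoint. Its sum $v$ is conjugating. By Lemma \ref{lem:local}, applied also with $\pi$ and $\rho$ exchanged, $X_v$ and $Y_v$ are complete sections.
\end{proof}

\subsection{Recovering the cost}

For a weight $m$, write $m^\rsc=m1_{\{0<F<1\}}$.

\begin{theorem}\label{thm:cost}
Let $m,m'$ be symmetric weights on a measured graph such that $N(m)\cong N(m')$ over $A$. Then $m$ vanishes on the absolutely continuous part if and only if $m'$ does, and $\int m^\rsc\,d\omega=\int(m')^\rsc\,d\omega$ for every invariant $\omega$.
\end{theorem}

\begin{proof}
Write $M=\Phi(B,H)=\Phi(B',H')$, where $H=H(m)$, $H'=H(m')$ and $A$ is the centre of both $B$ and $B'$. The $n$-th tensor power of $H$, or of $H'$, carries $n+1$ commuting actions of $A$. Their joint spectral measure is absolutely continuous with respect to the path measure $x_0$--$\cdots$--$x_n$. So in either Fock space, a Borel set of paths defines a projection, and we may speak of the paths that support a vector.

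\emph{Step 1. A canonical filtration.} For $0\le r<1$, let $N_r$ be generated by the elements of $M$ that lie in the spectral subspace $\{F\le r\}$ of the $A$-bimodule $\rL^2(M)$. By (F1), this subspace is supported on paths all of whose edges have level at most $r$. It contains $B$ and $H_{\le r}:=1_{\{F\le r\}}H$. Hence
\[
 N_r=\Phi(B,H_{\le r})=\Phi(B',H'_{\le r}).
\]
The $N_r$ generate $M$ if and only if $m$ vanishes on $\{F=1\}$, and likewise for $m'$. This proves the first assertion.

\emph{Step 2. Let $\zeta\in H$ be supported on $\{0<F<1\}$. In the Fock space of $H'$, the vector $\zeta$ is supported on paths with an edge $(x_{i-1},x_i)$ such that}
\begin{equation}\label{eq:dominant}
 \max\bigl(F(x_0,x_{i-1}),F(x_i,x_n)\bigr)<F(x_0,x_n).
\end{equation}
We may assume that $\zeta$ is bounded. Let $w\in M$, $\eta\in\rL^2(M)$ and $a,b,c\in A$. In the Fock space of $H$ we have $s(\zeta)^*=\ell(J\zeta)+\ell(\zeta)^*$, so
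\begin{align*}
 \langle awb\eta c,\zeta\rangle&=\langle s(\zeta)^*awb,\,c^*\eta^*\rangle\\
 &=\langle c(J\zeta)a\ot wb,\,\eta^*\rangle+\langle w,\,a^*\zeta c^*\ot\eta^*b^*\rangle .
\end{align*}
Thus the left side is the integral of $a(x)b(y)c(z)$ against a complex measure on $X^3$. This measure is absolutely continuous with respect to the sum of the path measures $z$--$x$--$y$ and $x$--$z$--$y$.

Now fix $0<i<n$ and a Borel set $U\subset X$. Take bounded vectors $\xi_1,\dots,\xi_n\in H'$ with $\xi_i=1_U\xi_i$ and $\xi_{i+1}=\xi_{i+1}1_{U^c}$. Let $w$ be the Wick word of $\xi_1\ot\dots\ot\xi_i$, and let $\eta=\xi_{i+1}\ot\dots\ot\xi_n$. Since $A$ is central in $B'$, we have $\ell(J\xi_i)^*b\eta=0$. So \eqref{eq:wick} gives
\[
 awb\eta c=a\xi_1\ot\dots\ot\xi_ib\ot\xi_{i+1}\ot\dots\ot\xi_nc .
\]
Hence the same complex measure is $E\mapsto\langle1_E(x_0,x_i,x_n)\,\xi_1\ot\dots\ot\xi_n,\zeta\rangle$, which is absolutely continuous with respect to the path measure $x$--$y$--$z$. By (F2), it vanishes on the set where $0<F(x,z)<1$ and both $F(x,y)$ and $F(y,z)$ are at least $F(x,z)$.

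The tensors just considered span the part of $H'^{\ot n}$ where $x_{i-1}\ne x_{i+1}$. Call a vertex $x_i$ \emph{early} if $F(x_0,x_i)<F(x_0,x_n)$, and \emph{late} if $F(x_i,x_n)<F(x_0,x_n)$. On the paths supporting $\zeta$, the vertex $x_0$ is early and $x_n$ is late. We have shown that each interior vertex with $x_{i-1}\neq x_{i+1}$ is early or late. By (F1), this covers every vertex adjacent to a non-discrete edge. Such an edge exists, and being early or late is preserved along discrete edges. So every vertex is early or late. The last early vertex is not $x_n$, and it is followed by a late one. This gives \eqref{eq:dominant}.

\emph{Step 3. Mass transport.} Identify $H$ with $p_m(\cS\ot\ell^2)$, and define $V_i:\cS\to H$ by $V_i\xi=p_m(\xi\ot\delta_i)$. Then $\sum_iV_iV_i^*=1$, and the spectral measures of the vectors $\zeta_i=V_i\Omega$ sum to $m\nu$.

For $0\le r<1$, let $\cE_r$ be the bimodule $\cE$ of Section \ref{sec:flex} for $N=N_r$. Inducing $1_{\{F>r\}}V_i$ gives bounded $N_r$-bimodule maps
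\[
 U_i^r:\cE_r\to\rL^2(M),\qquad w\Omega w'\mapsto w\,(1_{\{F>r\}}\zeta_i)\,w'.
\]
The sum $\sum_iU_i^r(U_i^r)^*$ is the projection onto the $H$-paths with exactly one edge of level greater than $r$. Under $U_i^r$, the variables $x,z$ correspond to the ends of the path, and $x',z'$ to the ends of that edge. Define $\zeta_j'$ and $U_j'^r$ in the same way from $H'$. By Step 1 these maps have the same domain $\cE_r$, so
\[
 T_{ji}^r=(U_j'^r)^*U_i^r
\]
is an endomorphism of $\cE_r$.

Let $E_r\subset X^4$ be the set where $F(x,x')$ and $F(z',z)$ are at most $r$, while $F(x,z)$ and $F(x',z')$ lie in $(r,1)$. Enumerate the rationals in $[0,1)$ as $r_1,r_2,\dots$, and put $D_l=E_{r_l}\setminus\bigcup_{l'<l}E_{r_{l'}}$. These sets are disjoint and flip invariant. The operator
\[
 \Pi_l=\sum_jU_j'^{r_l}\,1_{D_l}\,(U_j'^{r_l})^*
\]
is the projection onto the $H'$-paths having an edge with $(x_0,x_{i-1},x_i,x_n)\in D_l$. By (F1), such an edge is the unique edge of maximal level in its path. So the $\Pi_l$ are mutually orthogonal.

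We claim that $\sum_l\Pi_l$ fixes every $\zeta$ as in Step 2. For a path supporting $\zeta$, choose an edge as in \eqref{eq:dominant} and a rational $r$ strictly between the two sides of \eqref{eq:dominant}. If this edge has level at most $r$, then so do all edges of the path. The projection onto such paths is the projection onto $\rL^2(N_r)$, and it annihilates $1_{\{F>r\}}\zeta\in H$. So we may assume that the edge has level greater than $r$. Its level is less than $1$ by (F1), so $(x_0,x_{i-1},x_i,x_n)\in E_r$. This proves the claim.

Let $\omega=h\nu$ be invariant. Apply the claim to $1_{\{0<F<1\}}\zeta_i$, and use that $\Pi_l$ commutes with both outer actions of $A$. This gives
\[
 \int m^\rsc\,d\omega=\sum_{l,i,j}\int_{D_l}h(x,z)\,\|T_{ji}^{r_l}\Omega\|^2\,d\bp .
\]
Exchanging the roles of $H$ and $H'$ gives the same formula for $\int(m')^\rsc\,d\omega$, with $(T_{ji}^{r_l})^*$ in place of $T_{ji}^{r_l}$. By Lemma \ref{lem:frob} and the flip invariance of $D_l$, the two sums agree term by term.
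\end{proof}

\section{The classification}\label{sec:class}

\subsection{The complete invariant}

\begin{theorem}\label{thm:main}
Let $\pi$ be faithful with $\dim\pi_\ap\ge2$, let $\rho$ be arbitrary, and let $t>0$. Then $M_\pi^t\cong M_\rho$ if and only if conditions (1)--(3) of Theorem \ref{A} hold.
\end{theorem}

\begin{proof}
We start with a computation used in both directions. Assume (1), and let $\varphi:X\to Y$ be an equivalence. Let $k:X\to(0,1]$ and $k':Y\to(0,1]$ satisfy
\begin{equation}\label{eq:k}
 k=t\,(k'\circ\varphi)\,\varphi'.
\end{equation}
Let $e\in Q_\pi$ and $f\in Q_\rho$ be projections with centre valued traces $k$ and $k'$. Proposition \ref{prop:normal} gives $1_XM_\pi1_X=N(m)$ and $1_YM_\rho1_Y=N(m')$. Since $B\subset Q_\pi1_X$ is of type II$_1$ with the same centre, $e$ is unitarily conjugate in $Q_\pi$ to a projection of $B$, and similarly for $f$. Apply \eqref{eq:scale} and identify $Y$ with $X$ through $\varphi$. Then $eM_\pi e$ and $fM_\rho f$ are the algebras of the generating weights
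\[
 n=\frac m{k\ot k}\qquad\text{and}\qquad n'=\frac{m'}{k'\ot k'}\circ(\varphi\times\varphi)
\]
on the same measured graph $(X,k\Leb,\nu_\pi|_{X^2})$. Both weights are infinite on the discrete part. By Lemma \ref{lem:invariant}, the invariant measures of this graph are the measures $\tilde\omega=(k\ot k)\omega|_{X^2}$, with $\omega$ invariant for $\pi$. By the same lemma and \eqref{eq:k},
\begin{equation}\label{eq:costs}
 \int n^\rsc\,d\tilde\omega=c_\pi(\omega),\qquad\int(n')^\rsc\,d\tilde\omega=t^2c_\rho(\omega^\varphi).
\end{equation}

Suppose that $M_\pi^t\cong M_\rho$. Realise $M_\pi$ and $M_\rho$ as corners of one II$_1$ factor, with a trace giving their units the values $1$ and $t$. Lemma \ref{lem:local} gives (1). Take $v$ from Proposition \ref{prop:global}, and put $\varphi=\varphi_v$, $e=vv^*$ and $f=v^*v$. Conjugation by $v$ preserves the trace, which is \eqref{eq:k}. It gives an isomorphism $N(n)\cong N(n')$ over $A$. Now Theorem \ref{thm:cost} and \eqref{eq:costs} give (2) and (3).

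Conversely, assume (1)--(3). A non-faithful representation is periodic, so its graph is discrete with finite classes. This property is preserved by equivalences, so $\rho$ is faithful and $M_\rho$ is a factor. Choose $k,k'$ satisfying \eqref{eq:k}. If $\pi_\ac$ and $\rho_\ac$ are non-zero, multiply $k$ and $k'$ by a small constant, so that Corollary \ref{cor:ac} applies to $n$ and $n'$. We may then assume that both weights are infinite on the absolutely continuous part. In either case $n=n'$ outside the singular continuous part. By (3) and \eqref{eq:costs}, Theorem \ref{thm:flex} applies and gives $eM_\pi e\cong fM_\rho f$. The normalised traces of $e$ and $f$ have ratio $t$, so $M_\pi^t\cong M_\rho$.
\end{proof}

\begin{corollary}\label{cor:four}
Let $\pi,\rho$ have almost periodic parts of dimension at least two and no singular continuous part. Then $M_\pi\cong M_\rho$ if and only if $\Lambda_\pi,\Lambda_\rho$ are both finite or both infinite, and $\pi_\ac,\rho_\ac$ are both zero or both non-zero.
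\end{corollary}

\begin{proof}
The representation $\pi$ is non-faithful exactly when $\Lambda_\pi$ is finite and $\pi_\ac=0$. In that case $M_\pi\cong\rL^\infty([0,1])\ot\rL\FF_r$ with $r>1$ by \cite[Theorem 4.3]{Raum}. By Theorem \ref{thm:fgf} this is a single algebra, and it is not a factor.

For faithful representations apply Theorem \ref{thm:main}. All costs vanish. Given condition (2), an equivalence is just a non-singular isomorphism between the orbit relations of $\Lambda_\pi$ and $\Lambda_\rho$, restricted to complete sections. If both groups are finite, any non-singular isomorphism of fundamental domains will do. If both are infinite, the orbit relations are ergodic, amenable and measure preserving, so they are isomorphic \cite{CFW}. If just one group is finite, there is no equivalence, since only one of the restricted relations has finite classes.
\end{proof}

For infinite dimensional almost periodic representations, the isomorphisms above do not use Theorem \ref{thm:fgf}: it is not needed in Step 1 of Proposition \ref{prop:normal} when $d=\infty$, and Corollary \ref{cor:ac} does not occur.

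\subsection{Mixing singular spectrum}

For mixing spectrum, the invariant measures have a simple description.

\begin{lemma}\label{lem:mixing}
If $\pi_\rsc$ is mixing, a measure $h\nu_\pi$ carried by the singular continuous part is invariant if and only if it is preserved by $\Lambda_\pi^2$.
\end{lemma}

\begin{proof}
Let $\beta$ be the singular part of $\kappa=\kappa_\pi$ and let $\kappa_c$ be its non-atomic part. The Fourier coefficients of $\kappa_c$ tend to zero, so convolution by $\kappa_c$ is compact on $\rL^2(\TT)$. Let $f_n$ be the square root of the $n$-th Fej\'er mean of $\beta$. These functions are bounded in $\rL^2(\TT)$ and tend to zero almost everywhere, hence weakly. The Hellinger affinity $\mathrm{aff}(\beta_1,\beta_2)=\int\sqrt{d\beta_1\,d\beta_2}$ does not decrease under convolution by a probability measure. Therefore
\[
 \iint\mathrm{aff}(\delta_u*\beta,\delta_v*\beta)\,d\kappa_c(u)\,d\kappa_c(v)\le\|\kappa_c*f_n\|_2^2\to0 .
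\]
Let $g_u$ be the density of the $\kappa$-absolutely continuous part of $\delta_u*\beta$. The left side dominates $\|\int\sqrt{g_u}\,d\kappa_c(u)\|^2_{\rL^2(\kappa)}$. So $\delta_u*\beta\perp\kappa$ for $\kappa_c$-almost every $u$. In the notation of Proposition \ref{prop:level}, $u\prec s$ and $F(s)<1$ therefore force $u\in\Lambda_\pi$.

On $S$, put $u=x-x'$, $v=z'-z$ and $s=z-x$. Both $(u,v,s)$ and $(u,v,s+u+v)$ are generic, and hence $u\prec s$ and $v\prec s$. So where $0<F(x,z)<1$, condition \eqref{eq:inv} involves only translations by $\Lambda_\pi^2$. Elsewhere on $S$ both of its sides vanish.
\end{proof}

\begin{corollary}\label{cor:mult}
Let $\sigma\neq0$ be mixing with simple singular spectrum, and let $n,n'\in\{1,2,\dots,\infty\}$. Then $M^t_{2\cdot\triv\oplus n\sigma}\cong M_{2\cdot\triv\oplus n'\sigma}$ if and only if $n=t^2n'$. In particular, these factors are pairwise non-isomorphic, and their fundamental group is trivial for finite $n$.
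\end{corollary}

\begin{proof}
If $n=t^2n'$, take $\varphi=\mathrm{id}$ in Theorem \ref{thm:main}. Conversely, let $\varphi$ satisfy condition (3). The eigenvalue groups are trivial, so $\varphi$ is an automorphism of $\TT$. By Lemma \ref{lem:mixing}, every measure $h\nu_\pi$ on the singular continuous part is invariant. So (3) says that the multiplicity functions correspond pointwise, up to the factor $t^2\varphi'\ot\varphi'$. If $\mu$ is the spectral measure of $\sigma$, we obtain
\[
 n=t^2n'\,\varphi'(x)\,\varphi'(x+s)\qquad\text{for $\Leb\ot\mu$-almost every }(x,s).
\]
Thus $n$ is finite if and only if $n'$ is. In that case $\varphi'$ is invariant under rotation by $s-s'$ for $\mu\ot\mu$-almost every $(s,s')$. Since $\mu$ is non-atomic, some of these rotations are irrational. So $\varphi'$ is constant, hence equal to $1$, and $n=t^2n'$.
\end{proof}

The last result shows that the eigenvalue group cannot be forgotten, as it is in Corollary \ref{cor:four}, once there is singular continuous spectrum.

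\begin{corollary}\label{cor:group}
There are a mixing representation $\sigma$ with simple singular spectrum, and faithful two dimensional representations $\pi_1,\pi_2$, such that $M_{\pi_1\oplus\sigma}$ and $M_{\pi_2\oplus\sigma}$ are not stably isomorphic.
\end{corollary}

\begin{proof}
Let $\mu_0$ be a symmetric singular probability measure whose Fourier coefficients tend to zero; see \cite{HS} for examples. A singular measure is singular to Lebesgue almost all of its translates. So there is an irrational $\theta_1$ for which the measures $\delta_{j\theta_1}*\mu_0$, $j\in\ZZ$, are mutually singular. Put $\mu=\sum_j2^{-|j|}\delta_{j\theta_1}*\mu_0$, and choose an irrational $\theta_2$ for which the measures $\delta_{j\theta_2}*\mu$ are mutually singular. Let $\sigma$ have simple spectrum $\mu$, and let $\pi_i$ have eigenvalues $\pm\theta_i$.

For $\pi_1\oplus\sigma$, the function $m^\rsc$ is the indicator function of a disjoint union of infinitely many translates of one set by elements of $(\ZZ\theta_1)^2$. So every cost is $0$ or $\infty$. For $\pi_2\oplus\sigma$, consider the measure $\sum_j\Leb\ot(\delta_{j\theta_2}*\mu)$ in the coordinates $(x,z-x)$. It is invariant by Lemma \ref{lem:mixing}, and its cost is $\mu(\TT)\in(0,\infty)$. So condition (3) of Theorem \ref{A} fails for every $t$.
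\end{proof}

\end{document}
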